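\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bqo}{\mathsf{BQO}}
\newcommand{\delbqo}{\Delta^0_2\text{-}\mathsf{BQO}}
\newcommand{\rca}{\mathsf{RCA}}
\newcommand{\aca}{\mathsf{ACA}}
\newcommand{\atr}{\mathsf{ATR}}
\newcommand{\three}{\mathbf 3}
\newcommand{\tl}{\vartriangleleft}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\mathbin{\upharpoonright}}

\title[The three-element antichain and transfinite recursion]{A short route from the three-element antichain\\ to transfinite recursion}
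\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over $\rca_0$, Freund has derived $\aca_0^+$ from the statement that the antichain $\three$ with three elements is a better quasi order ($\bqo$), and $\atr_0$ from the statement that it is $\delbqo$. We obtain both results by one short argument, which needs no ordinal notations, no well ordering principles and no closure properties of $\bqo$s. The argument shows more: $\atr_0$ follows as soon as $\three$ is $\bqo$. Since the converse is known, this answers a question of Marcone and Montalb\'an.
\end{abstract}

\keywords{Better quasi order, reverse mathematics, arithmetical transfinite recursion}

\maketitle

\section{Introduction}

Better quasi orders were invented by C.~Nash-Williams~\cite{nash-williams} as a strengthening of well quasi orders that survives infinitary constructions. To define them, we identify subsets of $\mathbb N$ with their increasing enumerations. We write $\sqsubseteq$ for the initial segment relation and $X^-$ for the result of deleting the first entry of~$X$. A set $B\subseteq[\mathbb N]^{<\omega}$ is a barrier if its base $\bigcup B$ is infinite, every infinite subset of the base has an initial segment in~$B$, and no element of $B$ is a proper subset of another. Let $s\tl t$ mean that $s\sqsubseteq X$ and $t\sqsubseteq X^-$ hold for some $X\in[\mathbb N]^\omega$. A map $f$ from a barrier $B$ into a quasi order $Q$ is a bad array if we have $f(s)\not\leq_Q f(t)$ for all $s\tl t$ in~$B$. One says that $Q$ is $\bqo$ if it has no bad arrays. Following A.~Montalb\'an~\cite{montalban-fraisse}, one says that $Q$ is $\delbqo$ if no $\Delta^0_2$-function $F:[\mathbb N]^\omega\to Q$ satisfies $F(X)\not\leq_Q F(X^-)$ for all~$X$.

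Let $\three$ be the antichain on $\{0,1,2\}$. That $\three$ is $\bqo$ is a consequence of the clopen Ramsey theorem, and so it is provable by arithmetical transfinite recursion ($\atr_0$; see~\cite{marcone}, and~\cite{simpson} for reverse mathematics in general). The question of whether less will do was raised by A.~Marcone~\cite[Question~3.3]{marcone} and by Montalb\'an~\cite[Question~25]{montalban-open}. The first lower bounds are due to A.~Freund~\cite[Corollaries~3.9 and~3.14]{freund}. Over~$\rca_0$, he obtains arithmetical recursion along~$\mathbb N$ ($\aca_0^+$) when $\three$ is $\bqo$, and $\atr_0$ when $\three$ is $\delbqo$. The first bound was transferred to other finite orders in~\cite{fmps}. The second is not sharp, according to a recent preprint by A.\,D.~Chopra~\cite{chopra}.

Freund's proof, which is the only one that we know of, has several layers. He passes from $\three$ to sums of two incomparable well orders, and from there to hereditarily finite sets and to labelled trees. Ordinal notation systems are then mapped into these orders. Finally, set existence is recovered from the characterizations of $\aca_0$, $\aca_0^+$ and $\atr_0$ by well ordering principles, which are substantial theorems themselves (see~\cite{afshari-rathjen,marcone-montalban}).

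Here we dispense with these layers and construct the required sets directly. We show in $\rca_0$ that \emph{arithmetical transfinite recursion holds if $\three$ is $\bqo$}. This contains both of Freund's bounds and settles the question of Marcone and Montalb\'an. Apart from elementary computability, the proof uses three textbook facts: the characterization of $\aca_0$ by ranges of injections, K\H{o}nig's lemma in~$\aca_0$, and the normal form for $\Sigma^0_1$-formulas.

The argument has two steps. First, given a continuous map $F$ from $[\mathbb N]^\omega$ into a linear order, we find an $X$ for which $F(X),F(X^-),F(X^{--}),\ldots$ is monotone. Otherwise, the position of the first change of direction would yield a bad map into~$\three$. With the lexicographic order, it follows that countably many decidable properties can be made to stabilize along $X,X^-,X^{--},\ldots$ simultaneously. Secondly, we let each $X$ compute a guess at the result of a transfinite recursion. At any stage, $X$ trusts its guess about the earlier stages up to the first place where it differs from the guess of~$X^-$. Along the sequence from the first step, the guesses converge and the trusted parts eventually stop getting shorter. From then on they extend each other, and hence they agree with the limit. This forces the limit to obey the recursion.

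Several ingredients have precedents. Colouring by the parity of a waiting time is a standard device for graphs that are generated by a function (see~\cite{kst,todorcevic-vidnyanszky} for three-colourings of such graphs in the Borel setting). Our barrier is built by the method of P.~Cholak, Marcone and R.~Solomon~\cite[Section~5]{cms}, which Freund also uses to secure $\aca_0$ as a preliminary step. The use of the lexicographic order comes from the proof by D.~Hirschfeldt and R.~Shore~\cite{hirschfeldt-shore} that the ascending descending sequence principle yields cohesive sets. To approximate iterated jumps with the elements of a set as search bounds is classical in effective Ramsey theory~\cite{clote,fms,jockusch} (see also~\cite{cvz}), and approximations by finite strings are central in~\cite{marcone-montalban}. The Ramsey-theoretic arguments can draw on all subsets of a homogeneous set. Our point is that the tails of one set suffice when guesses are cut off at the first disagreement.

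\section{From three colours to convergence}\label{sect:convergence}

In this section we carry out the first step, and we pick up arithmetical comprehension on the way. For a finite or infinite sequence $q=\langle q_0,q_1,\ldots\rangle$, let $q[n]$ consist of the first $n$ entries and let $q^{-n}$ consist of the remaining ones, so that $q^-=q^{-1}$. The length of a finite sequence $q$ is denoted by~$|q|$.

\begin{definition}[$\rca_0$]
Let $q$ be a finite or infinite sequence in a linear order. The step from $q_i$ to $q_{i+1}$ goes up if $q_i\leq q_{i+1}$, and it goes down otherwise. We call $q$ monotone if all its steps go in the same direction. If $q$ is not monotone, let $r(q)\geq 2$ be the length of its longest monotone initial segment, and put
\begin{equation*}
c(q):=\begin{cases}
0 & \text{if $r(q)$ is even and the first step of $q$ goes up},\\
1 & \text{if $r(q)$ is even and the first step of $q$ goes down},\\
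2 & \text{if $r(q)$ is odd}.
\end{cases}
\end{equation*}
\end{definition}

Note that $c(q)$ does not change when $q$ is extended. It does change when the first entry is removed:

\begin{lemma}[$\rca_0$]\label{lem:colour}
If neither $q$ nor $q^-$ is monotone, we have $c(q)\neq c(q^-)$.
\end{lemma}
\begin{proof}
For $r(q)>2$ we have $r(q^-)=r(q)-1$, so that exactly one of the two colours is~$2$. For $r(q)=2$, the first steps of $q$ and $q^-$ go in opposite directions. We then have $c(q)\in\{0,1\}$ and $c(q^-)\in\{1-c(q),2\}$.
\end{proof}

A continuous function $F:[\mathbb N]^\omega\to L$ is represented by a partial map from $[\mathbb N]^{<\omega}$ to~$L$, also denoted by~$F$, whose domain exists as a set. We demand that values persist when the argument is extended, and that each $X\in[\mathbb N]^\omega$ has an initial segment~$s$ in the domain. We then put $F(X):=F(s)$. Any algorithm that reads entries of $X$ and halts for every~$X$ yields such a representation: let $F(s)$ be defined when the algorithm halts within $|s|$ steps and asks for no entries beyond those of~$s$. Here and below, algorithms may consult fixed sets as oracles.

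\begin{definition}[$\rca_0$]
Let $F:[\mathbb N]^\omega\to L$ be a continuous function into a linear order. The traces of $X\in[\mathbb N]^\omega$ and $s\in[\mathbb N]^{<\omega}$ are the sequences
\begin{equation*}
\tr(X):=\langle F(X^{-i})\,|\,i\in\mathbb N\rangle\quad\text{and}\quad\tr(s):=\langle F(s^{-i})\,|\,i<k\rangle,
\end{equation*}
where $k\leq|s|$ is maximal such that the listed values are defined. Let $T_F$ be the set of all $s\in[\mathbb N]^{<\omega}$ with monotone trace.
\end{definition}

Since $s\sqsubseteq t$ implies $\tr(s)\sqsubseteq\tr(t)$, the set $T_F$ is a tree. Also, $\tr(X)$ is the union of the sequences $\tr(X[n])$, and we have $\tr(X^-)=\tr(X)^-$. Let $s\ll t$ express that we have $|s|=|t|$ and $s_i\leq t_i$ for all $i<|s|$. The next proposition is the only place where we apply the definition of~$\bqo$.

\begin{proposition}[$\rca_0$]\label{prop:bounded}
Assume that $\three$ is $\bqo$. For any continuous function $F$ from $[\mathbb N]^\omega$ into a linear order, there is a $Y\in[\mathbb N]^\omega$ such that each $l\in\mathbb N$ admits an $s\in T_F$ with $s\ll Y[l]$.
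\end{proposition}
\begin{proof}
As there are only finitely many $s\ll t$ for given $t$, we can form
\begin{equation*}
S:=\{t\in[\mathbb N]^{<\omega}\,|\,s\ll t\text{ for some }s\in T_F\}.
\end{equation*}
This set includes $T_F$ and is closed upwards under~$\ll$. Let $B$ consist of those $t\notin S$ whose proper initial segments all lie in~$S$. If the proposition fails, every infinite set has an initial segment in~$B$. This segment is non-empty, so $B$ has base~$\mathbb N$.

To see that $B$ is a barrier, suppose that $t\in B$ is a proper subset of $u\in B$. For $n=|t|<|u|$ we get $u[n]\in S$ and $u[n]\ll t$. This yields $t\in S$, which is false.

No element of $B$ lies in $T_F$, so we can define $f:B\to\three$ by $f(t):=c(\tr(t))$. Given $t\tl u$ in~$B$, pick an infinite $X$ with $t\sqsubseteq X$ and $u\sqsubseteq X^-$. Lemma~\ref{lem:colour} shows
\begin{equation*}
f(t)=c(\tr(X))\neq c(\tr(X)^-)=f(u).
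\end{equation*}
So $f$ is a bad array, contrary to our assumption.
\end{proof}

We would like to apply K\H{o}nig's lemma in order to get a path through~$T_F$. It is made available by the following result, which is Corollary~2.11 of~\cite{freund}. We give a direct proof.

\begin{corollary}[$\rca_0$]\label{cor:aca}
If $\three$ is $\bqo$, then arithmetical comprehension holds.
\end{corollary}
\begin{proof}
By~\cite[Lemma~III.1.3]{simpson}, it is enough to form the range of a given injection $h:\mathbb N\to\mathbb N$. For $s\in[\mathbb N]^{<\omega}$ with $|s|\geq2$ we put
\begin{equation*}
F(s):=\min\{h(k)\,|\,s_0\leq k<s_1\}.
\end{equation*}
Take $Y=\langle y_0,y_1,\ldots\rangle$ as in the proposition. We show that $h(k)=n$ implies $k<y_{n+1}$, so that the range of $h$ is defined by a bounded search.

Let $b:=\max\{h(j)\,|\,j<y_1\}$ and choose $s\in T_F$ with $s\ll Y[b+k+3]$. The trace of $s$ has at least $b+2$ entries, and the first is at most~$b$. Hence its steps cannot all go down, so they all go up. The entries are distinct because $h$ is injective. We thus have $i\leq F(s^{-i})$ for $i<|s|-1$. If $k<s_0$, our claim follows from $s_0\leq y_0$. Otherwise we find an $i$ with $s_i\leq k<s_{i+1}$, as the last entry of $s$ exceeds~$k$. This gives $i\leq F(s^{-i})\leq h(k)=n$ and then $k<s_{i+1}\leq y_{i+1}\leq y_{n+1}$.
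\end{proof}

We can now complete the first step.

\begin{corollary}[$\rca_0$]\label{cor:convergence}
Assume that $\three$ is $\bqo$. Let $P(n,X)$ be a relation that is decided by an algorithm which halts for all $n\in\mathbb N$ and $X\in[\mathbb N]^\omega$. Then there is an $X\in[\mathbb N]^\omega$ such that, for each~$n$, the truth value of $P(n,X^{-i})$ is the same for all large~$i$.
\end{corollary}
\begin{proof}
Let $F(X)$ be the binary string that lists the truth values of $P(n,X)$ for $n<\min X$. Order the binary strings lexicographically, and take $Y$ as in Proposition~\ref{prop:bounded}. The elements $s\in T_F$ with $s\ll Y[|s|]$ form an infinite tree that is finitely branching. By Corollary~\ref{cor:aca} and K\H{o}nig's lemma~\cite[Theorem~III.7.2]{simpson}, this tree has a path~$X$. The sequence of strings $F(X^{-i})$ is then monotone. For $i>n$, the string $F(X^{-i})$ has length above~$n$. Its first $n+1$ digits vary in a finite linear order, where they are weakly increasing or weakly decreasing in~$i$. Hence they are eventually constant.
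\end{proof}

\section{Guesses and transfinite recursion}\label{sect:atr}

In this section we obtain the result of a transfinite recursion as a limit of computable guesses. Given a well order~$\Omega$, we view $\mathbb N\times\Omega$ as a subset of $\mathbb N$ via pairing. For $H\subseteq\mathbb N\times\Omega$ we put $H_{<\alpha}:=\{\langle n,\beta\rangle\in H\,|\,\beta<_\Omega\alpha\}$. Arithmetical transfinite recursion asserts, for each arithmetical formula $\theta$ (possibly with parameters) and any well order~$\Omega$, that some $H\subseteq\mathbb N\times\Omega$ satisfies
\begin{equation}\label{eq:recursion}
\langle n,\alpha\rangle\in H\quad\Leftrightarrow\quad\theta(n,\alpha,H_{<\alpha})\qquad\text{for all $n\in\mathbb N$ and $\alpha\in\Omega$}.
\end{equation}

\begin{remark}\label{rmk:sigma}
It is well known that, over $\aca_0$, one only needs to treat $\Sigma^0_1$-formulas. We recall the reason. Any arithmetical formula is equivalent to some~$\theta_k$, where $\theta_0$ is bounded and $\theta_{j+1}(n,\alpha,Z)$ is $\exists m\,\neg\theta_j(\langle n,m\rangle,\alpha,Z)$. Use recursion along the lexicographic order $\Omega\times\{0,\ldots,k\}$, and let stage $(\alpha,j)$ produce $\{n\,|\,\theta_j(n,\alpha,Z)\}$, where $Z$ collects the stages $(\beta,k)$ for $\beta<_\Omega\alpha$. This is a $\Sigma^0_1$-recursion, because $\theta_0$ is bounded and stage $(\alpha,j+1)$ is $\Sigma^0_1$ in stage $(\alpha,j)$. The stages $(\alpha,k)$ make up the desired set~$H$.
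\end{remark}

Let us thus fix a well order $\Omega$ and a $\Sigma^0_1$-formula~$\theta$. We write $Z\res m$ for the binary string that lists the first $m$ values of the characteristic function of~$Z$. The normal form theorem~\cite[Theorem~II.2.7]{simpson} provides a relation~$R$, decidable in the parameters of~$\theta$, such that we have
\begin{equation}\label{eq:normal-form}
\theta(n,\alpha,Z)\quad\Leftrightarrow\quad R(n,\alpha,Z\res m)\text{ for some }m\in\mathbb N.
\end{equation}
We may assume that $R(n,\alpha,\sigma)$ is preserved when the string $\sigma$ is extended. In the following, $G(X)$ is the guess of~$X$, and $\sigma_\alpha(X)$ is the part that is trusted at stage~$\alpha$.

\begin{definition}[$\aca_0$]\label{def:guess}
For $X\in[\mathbb N]^\omega$ and $\alpha\in\Omega$, we determine a binary string $\sigma_\alpha(X)$ and a set $G(X)\subseteq\mathbb N\times\Omega$ by the following clauses:
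\begin{enumerate}[label=(\roman*)]
\item $\sigma_\alpha(X)$ is the longest common initial segment of the two strings
\begin{equation*}
G(X)_{<\alpha}\res\min X\qquad\text{and}\qquad G(X^-)_{<\alpha}\res\min X,
\end{equation*}
\item $\langle n,\alpha\rangle\in G(X)$ holds precisely if we have $R(n,\alpha,\sigma_\alpha(X))$.
\end{enumerate}
\end{definition}

No transfinite recursion axiom is involved here. We read the clauses as a program that calls itself, as justified by the recursion theorem. To compute $\sigma_\alpha(X)$, it goes through the finitely many pairs $\langle n,\beta\rangle<\min X$ with $\beta<_\Omega\alpha$. For each of them, it calls for $\sigma_\beta(X)$ and $\sigma_\beta(X^-)$ and evaluates~(ii). It then compares the two strings in~(i).

\begin{lemma}[$\aca_0$]\label{lem:total}
The computation of $\sigma_\alpha(X)$ halts for all $\alpha\in\Omega$ and $X\in[\mathbb N]^\omega$.
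\end{lemma}
\begin{proof}
Fix $X$. By arithmetical comprehension, we can form the set of all $\alpha\in\Omega$ such that the computation of $\sigma_\alpha(X^{-i})$ diverges for some~$i$. If this set is non-empty, it has a least element~$\alpha$. But the computation of $\sigma_\alpha(X^{-i})$ calls for only finitely many values $\sigma_\beta(X^{-i})$ and $\sigma_\beta(X^{-(i+1)})$, all with $\beta<_\Omega\alpha$. So it halts for every~$i$, which is a contradiction.
\end{proof}

We come to the second step of the argument.

\begin{theorem}[$\rca_0$]\label{thm:main}
If $\three$ is $\bqo$, then arithmetical transfinite recursion holds.
\end{theorem}
\begin{proof}
Corollary~\ref{cor:aca} allows us to argue in $\aca_0$. By Remark~\ref{rmk:sigma}, it is enough to solve~\eqref{eq:recursion} for $\Omega$ and $\theta$ as fixed above. Due to Lemma~\ref{lem:total}, a single algorithm decides all of the countably many properties
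\begin{equation*}
\langle n,\alpha\rangle\in G(X)\qquad\text{and}\qquad|\sigma_\alpha(X)|\leq|\sigma_\alpha(X^-)|
\end{equation*}
of a set $X\in[\mathbb N]^\omega$, where $n\in\mathbb N$ and $\alpha\in\Omega$. Use Corollary~\ref{cor:convergence} to fix an $X$ such that each of them has an eventually constant truth value on the sets~$X^{-i}$. In particular, the sets $G(X^{-i})$ converge pointwise. Their limit $H$ exists by arithmetical comprehension.

To verify~\eqref{eq:recursion}, we fix $\alpha\in\Omega$ and abbreviate $\tau_i:=\sigma_\alpha(X^{-i})$. We make two observations:
\begin{enumerate}[label=(\alph*)]
\item For each $m$ we have $H_{<\alpha}\res m\sqsubseteq\tau_i$ when $i$ is large. Indeed, for large~$i$ we have $\min X^{-i}\geq m$, and both $G(X^{-i})$ and $G(X^{-(i+1)})$ agree with $H$ below~$m$.
\item We have $\tau_i\sqsubseteq\tau_{i+1}$ when $i$ is large. Indeed, both strings are initial segments of the characteristic function of $G(X^{-(i+1)})_{<\alpha}$, so that we only need to compare their lengths. By the choice of~$X$, the inequality $|\tau_i|\leq|\tau_{i+1}|$ is true for all large $i$ or false for all large~$i$. The second option would yield an infinite descent in~$\mathbb N$.
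\end{enumerate}
By~(b), the strings $\tau_i$ form an increasing chain from some point on. By~(a), the union of this chain is the characteristic function of~$H_{<\alpha}$. Since $R$ is preserved under extensions, clause~(ii) of Definition~\ref{def:guess} and equivalence~\eqref{eq:normal-form} yield
\begin{align*}
\langle n,\alpha\rangle\in H\quad&\Leftrightarrow\quad R(n,\alpha,\tau_i)\text{ for all large }i\\
&\Leftrightarrow\quad R(n,\alpha,H_{<\alpha}\res m)\text{ for some }m\quad\Leftrightarrow\quad\theta(n,\alpha,H_{<\alpha}).\qedhere
\end{align*}
\end{proof}

The two main results of Freund~\cite{freund} follow at once. As in his paper, a $\Delta^0_2$-function is given in $\rca_0$ by a $\Sigma^0_2$-definition of its graph, in which parameters are allowed.

\begin{corollary}[$\rca_0$; \cite{freund}]
If $\three$ is $\bqo$, we have arithmetical recursion along~$\mathbb N$. If $\three$ is $\delbqo$, we have arithmetical transfinite recursion.
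\end{corollary}
\begin{proof}
The first claim is the case $\Omega=\mathbb N$ of the theorem. For the second, recall that the hypothesis of the theorem was only used in Proposition~\ref{prop:bounded}, to exclude a bad array $f:B\to\three$ on a barrier with base~$\mathbb N$. Given such an array, put $F(X):=f(t)$ for the unique $t\in B$ with $t\sqsubseteq X$. Then $F$ has a $\Sigma^0_1$-graph and satisfies $F(X)\neq F(X^-)$ for all~$X$. So these arrays are also excluded when $\three$ is $\delbqo$.
\end{proof}

Finally, we combine Theorem~\ref{thm:main} with the known fact that $\atr_0$ proves $\three$ to be $\bqo$ (see~\cite{marcone}).

\begin{corollary}[$\rca_0$]
The order $\three$ is $\bqo$ if and only if arithmetical transfinite recursion holds.
\end{corollary}

\end{document}
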